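\documentclass{scrartcl}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Kn}{K_n^{(k)}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{The hypergraph Oberwolfach problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Oberwolfach problem asks for a decomposition of the complete graph into copies of a given $2$-factor. Glock, K\"uhn and Osthus conjectured a hypergraph analogue: if $n$ is large and divides $\binom nk$, then the complete $k$-uniform hypergraph on $n$ vertices decomposes into copies of any spanning union of disjoint tight cycles, each on at least $2k-1$ vertices. We prove this conjecture in a stronger form. The factors may differ from one another, their cycles may have as few as $k+2$ vertices, and tight cycles may be replaced by $\ell$-cycles for any $1\le \ell<k$. As consequences, we obtain a conjecture of K\"uhn and Osthus on decompositions into Hamilton $\ell$-cycles, and the wreath conjecture of Baranyai and Katona whenever $n$ is large in terms of $k$.
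\end{abstract}

\section{Introduction}

\subsection{Background and results}

A classical construction of Walecki partitions the edges of $K_n$ into Hamilton cycles whenever $n$ is odd. In 1967, Ringel asked whether the Hamilton cycle can be replaced by any other $2$-regular graph on $n$ vertices. This is the \emph{Oberwolfach problem}. It was solved for large $n$ by Glock, Joos, Kim, K\"uhn and Osthus~\cite{GJKKO}, and Keevash and Staden~\cite{KS} then showed that one may prescribe an arbitrary list of $(n-1)/2$ such graphs.

We study the same question for $k$-uniform hypergraphs, or \emph{$k$-graphs}. Let $1\le\ell<k$ and let $q>k$ be a multiple of $k-\ell$. The \emph{$\ell$-cycle} on $q$ vertices has vertex set $\Z_q$ and edges $\{j+1,\dots,j+k\}$, where $j$ runs over the multiples of $k-\ell$. It is \emph{tight} if $\ell=k-1$. An \emph{$\ell$-cycle factor} is a vertex-disjoint union of $\ell$-cycles. On $n$ vertices it has $n/(k-\ell)$ edges, so its copies can decompose the complete $k$-graph $\Kn$ only if this number divides $\binom nk$.

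\begin{conjecture}[Glock, K\"uhn and Osthus~\cite{GKO}]\label{conj}
Let $k\ge3$ and let $n$ be sufficiently large, with $n\mid\binom nk$. If $F$ is a tight cycle factor on $n$ vertices whose cycles each have at least $2k-1$ vertices, then $\Kn$ has a decomposition into copies of $F$.
\end{conjecture}

The case of a single cycle was conjectured earlier by Bailey and Stevens~\cite{BS}. Approximate decompositions, which miss $o(n^k)$ edges, were found for Hamilton cycles by Frieze and Krivelevich~\cite{FK}, by Frieze, Krivelevich and Loh~\cite{FKL} and by Bal and Frieze~\cite{BF}, under extra divisibility assumptions. Ehard and Joos~\cite{EJ} proved the approximate version of Conjecture~\ref{conj} for every $F$, and put forward a variant of the conjecture. Joos, K\"uhn and Sch\"ulke~\cite{JKS} found approximate decompositions into cycle factors in a wide class of dense $k$-graphs. Exact results on spanning structures include Baranyai's theorem on perfect matchings~\cite{Bar}, its recent minimum degree version by Cheng, Glock and Lane~\cite{CGL}, the resolvable designs of Keevash~\cite{K2}, and the decompositions into Hamilton Berge cycles of K\"uhn and Osthus~\cite{KO}.

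Our main result proves Conjecture~\ref{conj}. Like the theorem of Keevash and Staden, it allows the factors to be different.

\begin{theorem}\label{thm:main}
For every $k\ge3$ there exists $n_0$ such that the following holds for all $n\ge n_0$ and $1\le\ell<k$. Let $F_1,\dots,F_N$ be $k$-uniform $\ell$-cycle factors on $n$ vertices in which every cycle has at least $k+2$ vertices. If $\sum_j e(F_j)=\binom nk$, then $\Kn$ has a decomposition into copies of $F_1,\dots,F_N$.
\end{theorem}

The bound $k+2$ cannot be lowered in general.

\begin{proposition}\label{prop:short}
Let $k=4$ or $k\ge6$. There are infinitely many multiples $n$ of $k+1$ such that $n\mid\binom nk$, but $\Kn$ has no decomposition into tight cycles on $k+1$ vertices.
\end{proposition}

\subsection{Corollaries for Hamilton cycles and wreaths}

Taking each factor to be a single cycle gives the following statement, which was conjectured by K\"uhn and Osthus~\cite{KO}.

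\begin{corollary}\label{cor:ham}
Let $k\ge3$, let $1\le\ell<k$ and let $n$ be sufficiently large. Then $\Kn$ has a decomposition into Hamilton $\ell$-cycles if and only if $k-\ell$ divides $n$ and $n/(k-\ell)$ divides $\binom nk$.
\end{corollary}

Given a cyclic ordering $(v_j)_{j\in\Z_n}$ of the vertices, the sets $\{v_{jk+1},\dots,v_{jk+k}\}$ with $j\in\Z$ form a \emph{wreath}. Baranyai~\cite{Bar} and Katona~\cite{Kat} conjectured that $\Kn$ can always be decomposed into wreaths; see Petr and Turek~\cite{PT} for a recent account.

\begin{corollary}\label{cor:wreath}
For every $k\ge3$ and all sufficiently large $n$, the $k$-graph $\Kn$ has a decomposition into wreaths.
\end{corollary}

Indeed, let $s=\gcd(n,k)$. If $s=k$, this is Baranyai's theorem. Otherwise a wreath is a Hamilton $(k-s)$-cycle, and $n/s$ divides $\binom nk$ because $k\binom nk=n\binom{n-1}{k-1}$. So Corollary~\ref{cor:ham} applies.

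\subsection{Paper outline and proof overview}

Proposition~\ref{prop:short} is proved in Section~\ref{sec:short}, and Section~\ref{sec:prelim} states the results that we quote. Sections~\ref{sec:tiles}--\ref{sec:proof} prove Theorem~\ref{thm:main}, and Section~\ref{sec:open} raises some further questions.

Our starting point is an idea that Behague, Di Braccio, Granet and Lo~\cite{BDGL} used to find compatible Hamilton cycles in dense graphs (see~\cite{AG,KLS} for a related device). They build paths from a chain of matchings. As their constraints involve only adjacent edges, fixing every second matching leaves separate problems for the others. By regularising the constraints beforehand, they make these problems almost regular.

We follow the same two steps, for all factors at once. No edge of a $k$-uniform cycle reaches across $k-1$ consecutive vertices. So fixing the images of such intervals splits a factor into parts of bounded size, which interact only by competing for vertices and edges. We single out linearly many of these parts in each factor and call them \emph{holes}. The two intervals next to a hole are placed by a linear rule, as mirror images of each other. This rule is the main new ingredient. After a change of coordinates, the ways to fill a hole become the copies of a fixed $k$-graph in an auxiliary $k$-graph, with no prescribed vertices (Section~\ref{sec:tiles}). Filling all holes is then a bounded number of design problems, to which a theorem of Keevash applies.

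The linear rule does not treat all edges of $\Kn$ alike, and we correct this in Section~\ref{sec:reg}. In Section~\ref{sec:cover} we embed everything except the holes. In Section~\ref{sec:absorb} we share out the remainder between the design problems so that each satisfies its divisibility conditions exactly.

Several other ideas are borrowed. Naming a factor by $k-1$ auxiliary vertices comes from Keevash's construction of resolvable designs~\cite{K2}. For graphs, long cycles were obtained from designs by rewiring short ones in~\cite{GJKKO,KS}. The signed octahedra in Section~\ref{sec:absorb} go back to Graver and Jurkat~\cite{GJ} and Wilson~\cite{Wil}, and the passage from a sparse signed solution to a true one by random greedy exchanges follows the pattern of~\cite{K1}.

\subsection{Notation}

We write $[n]=\{1,\dots,n\}$. An \emph{interval} of a cycle is a set of consecutive vertices. Asymptotic notation refers to $n\to\infty$ and is uniform over all vertices, edges and other objects under discussion. An event holds \emph{with high probability} if its failure probability is smaller than every fixed power of $1/n$. We take union bounds over polynomially many such events without comment.

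A \emph{weighted family} is a list of sets with non-negative weights. The \emph{load} of an element, or of a pair of distinct elements, is the total weight of the sets containing it. We write $\one_X$ for the indicator vector of a set $X$, and $\br d$ for that of a single element $d$. For a vertex set $A$ and vertices $x,y$, we abbreviate $A\cup\{x\}$ to $Ax$ and $A\cup\{x,y\}$ to $Axy$.

\section{A divisibility obstruction}\label{sec:short}

\begin{proof}[Proof of Proposition~\ref{prop:short}]
There is a prime $p$ with $(k+1)/2<p<k$. This is clear for $k\in\{4,6\}$ and follows from Bertrand's postulate for $k\ge7$. The numbers $p$, $k$ and $k+1$ are pairwise coprime, so infinitely many multiples $n$ of $k+1$ satisfy $n\equiv1\pmod k$ and $n\equiv k\pmod p$. As $\gcd(n,k)=1$, we have $n\mid\binom nk$. The tight cycle on $k+1$ vertices is complete, so a set of $k+1-p$ vertices lies in $0$ or $p$ of its edges. In $\Kn$, such a set lies in $\binom{n-k+p-1}{p-1}\equiv1\pmod p$ edges.
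\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Probabilistic estimates}

The first two inequalities can be found in~\cite{McD}.

\begin{lemma}[Bernstein's inequality]\label{lem:bern}
If $X$ is a sum of independent random variables with values in $[0,B]$, then for all $t>0$,
\[\PP(|X-\EE X|\ge t)\le2\exp\left(-\frac{t^2}{2B(\EE X+t)}\right).\]
\end{lemma}

\begin{lemma}[McDiarmid's inequality]\label{lem:mcd}
Let $X$ be a function of independent random variables, such that changing the $j$th one changes $X$ by at most $c_j$. Then $\PP(|X-\EE X|\ge t)\le2\exp(-2t^2/\sum_jc_j^2)$ for all $t>0$.
\end{lemma}

\begin{corollary}\label{cor:conc}
Let $\mathcal Q$ be a family of sets of size $O(1)$, with weights $\omega(Q)$ of total $O(1)$, in which every element has load $O(n^{-1/3})$. Give the elements independent random labels, and let $\xi_Q=O(1)$ be determined by the labels in $Q$. Then with high probability $\sum_Q\omega(Q)\xi_Q$ is within $n^{-1/10}$ of its mean.
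\end{corollary}

\begin{proof}
In Lemma~\ref{lem:mcd} we have $\max_jc_j=O(n^{-1/3})$ and $\sum_jc_j=O(1)$.
\end{proof}

Let $\phi$ be a uniformly random bijection between two sets of size $n$. An event is \emph{canonical} if it specifies the images of $k$ elements, so it has probability $p_*=(n-k)!/n!$. Two such events \emph{conflict} if they cannot both occur. The next lemma is the lopsided local lemma of Erd\H{o}s and Spencer~\cite{ES} in the setting of Lu and Sz\'ekely~\cite{LS}. Its second assertion is the inductive statement in the usual proof.

\begin{lemma}\label{lem:lll}
Suppose that each member of a family of canonical events conflicts with at most $1/(4p_*)$ others. Then with positive probability none of them occurs. Moreover, each has probability at most $2p_*$ given that none of the others occurs.
\end{lemma}

\subsection{Matchings}

\begin{theorem}[Ehard, Glock and Joos~{\cite[Theorem 1.2]{EGJ}}]\label{thm:egj}
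Let $\delta\in(0,1)$, $r\ge2$ and $\varepsilon=\delta/(50r^2)$, and let $\Delta$ be sufficiently large. Let $\mathcal H$ be an $r$-graph with maximum degree at most $\Delta$, all pair degrees at most $\Delta^{1-\delta}$, and at most $\exp(\Delta^{\varepsilon^2})$ edges. Consider at most $\exp(\Delta^{\varepsilon^2})$ functions $\omega\colon E(\mathcal H)\to\mathbb R_{\ge0}$, each with $\omega(E(\mathcal H))\ge\Delta^{1+\delta}\max_e\omega(e)$. Then $\mathcal H$ has a matching $\mathcal M$ with $\omega(\mathcal M)=(1\pm\Delta^{-\varepsilon})\omega(E(\mathcal H))/\Delta$ for each of them.
\end{theorem}

\begin{corollary}\label{cor:nibble}
Consider a weighted family of sets, of sizes between $2$ and $O(1)$, in a ground set of size $n^{O(1)}$. Suppose that every element has load $1+o(1)$ and every pair has load $O(n^{-1/3})$. Given $n^{O(1)}$ subsets $S$ of the ground set, there are disjoint members of the family which leave $o(|S|+n)$ elements of each $S$ uncovered.
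\end{corollary}

\begin{proof}
Merge equal sets, and keep each set independently with probability $n^{1/4}$ times its weight. By Lemma~\ref{lem:bern}, with high probability all degrees are $(1+o(1))n^{1/4}$ and all pair degrees are at most $\log^2n$. Make the sets equal in size by giving them private new elements. Now apply Theorem~\ref{thm:egj} with $\delta=1/2$ and the functions $Q\mapsto|Q\cap S|$ for those $S$ with $|S|\ge n^{1/2}$.
\end{proof}

\subsection{Designs}

Let $H$ and $G$ be $k$-graphs with vertex partitions $(P_1,\dots,P_r)$ and $(P_1',\dots,P_r')$. The \emph{index} of a vertex set is the vector of sizes of its intersections with the parts. The \emph{density} of an index in $G$ is the proportion of the $k$-sets with that index which are edges of $G$. A \emph{partite copy} of $H$ is its image under an injection taking each $P_j$ into $P_j'$; it need not be a subgraph of $G$.

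We call $G$ \emph{$(\varepsilon,h)$-typical} if the following holds for any $h'\le h$ distinct $(k-1)$-sets $f_1,\dots,f_{h'}$ and any part $P_j'$. The number of $v\in P_j'$ such that every $f_i\cup\{v\}$ is an edge is $(1\pm h'\varepsilon)|P_j'|\prod_i\delta_i$, where $\delta_i$ is the density of the index obtained by adding $1$ to the $j$th entry of the index of $f_i$.

\begin{theorem}[Keevash~\cite{K3}]\label{thm:design}
For every partitioned $k$-graph $H$ and every $\beta>0$ there are $\varepsilon>0$ and $h$ such that the following holds for large $n$. Let $G$ be $(\varepsilon,h)$-typical, with parts of sizes between $\beta n$ and $n/\beta$. Suppose that the indices of the edges of $H$ have density at least $\beta$ in $G$, and all other indices have density $0$. If $\one_{E(G)}$ is an integer combination of indicator vectors of edge sets of partite copies of $H$, then $G$ has a decomposition into partite copies of $H$.
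\end{theorem}

This follows from the generalised partite theorem of~\cite{K3} (Theorem~3.2 in the arXiv version), which is a case of~\cite[Theorem 7.8]{K2}. That theorem allows part sizes to differ by a factor of $h=2^{50|V(H)|^3}$, and we can make $h\ge\beta^{-2}$ by adding isolated vertices to $H$. In place of our last hypothesis, it asks that the vector of degrees of each vertex set, counted by index, lies in the group generated by the corresponding vectors in $H$. This condition is linear and holds for every partite copy, so our hypothesis implies it.

\section{Junctions and tiles}\label{sec:tiles}

Fix $k$ and $\ell$, and put $s=k-\ell$. From now on we consider a sequence of instances of Theorem~\ref{thm:main} with $n\to\infty$. Our aim is to show that, after passing to a subsequence, all sufficiently large instances have a decomposition. Implicit constants may depend on this subsequence. Note that $N=\Theta(n^{k-1})$.

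Let $b$ be an integer which is sufficiently large in terms of $k$, and set $L=8b^2$ and $m=\lfloor n/L\rfloor$. Partition $V=V(\Kn)$ into $W_1,\dots,W_L$, where $|W_a|=m$ for $a<L$. Thus $|W_L|=m+O(1)$. We identify $W_a$ with $\{a\}\times\Z_{|W_a|}$ and call $a$ the \emph{letter} of its vertices. The \emph{pattern} of a set of vertices, or of a word, is its multiset of letters.

\subsection{Cutting the factors}

A cycle is \emph{long} if it has more than $2b$ vertices. A factor has \emph{kind} $0$ if at least half of its vertices lie in long cycles. These cycles then contain at least $n/(8b)\ge m$ disjoint intervals of $2b$ vertices. Any other factor has, for some $q\le2b$, at least $n/(8b^2)\ge m$ cycles on $q$ vertices, and we take one such $q$ as its kind. Pass to a subsequence along which the proportion of factors of each kind converges, and call a kind \emph{common} if the limit is positive.

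We divide the common kinds into $O(1)$ \emph{classes} $\tau$, each with a length $b_\tau$ and an alphabet $\Sigma_\tau$.
\begin{itemize}
\item A common kind $q>0$ has one \emph{cycle class}, with $b_\tau=q$ and $\Sigma_\tau=[L]$.
\item If kind $0$ is common, it has one \emph{path class} for each choice of an \emph{offset} in $\Z_s$ and of distinct letters $a_1,\dots,a_{k-1},a'_1,\dots,a'_{k-1}\in[L-1]$. Here $b_\tau=b$, and $\Sigma_\tau$ consists of the other $L-2k+2$ letters of $[L]$. Let $\Sigma_\tau^-$ and $\Sigma_\tau^+$ be its lower and upper halves.
\end{itemize}
Let $V_\tau=\bigcup_{a\in\Sigma_\tau}W_a$. Any $k+2$ vertices lie in $V_\tau$ for some class $\tau$.

Give each class $\tau$ exactly $N_\tau=m^{k-2}m_\tau$ factors of its kind. Here the integer $m_\tau$ is the same for all classes of that kind and is as large as possible, so $m_\tau=\Theta(n)$. The remaining $o(n^{k-1})$ factors are \emph{exceptional}. We rename the factors in class $\tau$ as $F_c$, where $c$ runs over the \emph{colours}
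\[c=(\tau,g_1,\dots,g_{k-2},t),\qquad g_1,\dots,g_{k-2}\in\Z_m,\quad t\in\Z_{m_\tau}.\]

In each $F_c$ we choose $m$ disjoint \emph{blocks}, indexed by $i\in\Z_m$, each containing a \emph{hole} with $b_\tau$ vertices. In a cycle class, a block is a cycle on $b_\tau$ vertices, and all of it is the hole. We number its vertices cyclically so that the first $k$ form an edge. In a path class, a block is an interval of a long cycle, made up of
\[\underbrace{\text{buffer}}_{k},\quad\underbrace{\text{left junction}}_{k-1},\quad\underbrace{\text{hole}}_{b},\quad\underbrace{\text{right junction}}_{k-1},\quad\underbrace{\text{buffer}}_{k}\]
in this order, with the indicated numbers of vertices. We choose it so that edges start at those positions of the block which are congruent to the offset modulo $s$. Every interval of $2b$ vertices contains such a block. Thus all blocks in a class have their edges in the same positions.

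We now fix the images of the junctions. Put $g_0=0$. In block $i$ of $F_c$, the $j$th vertices of the left and right junctions, both counted away from the hole, are mapped to
\begin{equation}\label{eq:junction}
(a_j,\,i+g_{j-1})\qquad\text{and}\qquad(a'_j,\,i+g_{j-1}),
\end{equation}
respectively. The following is immediate.

\begin{fact}\label{fact:junction}
For each colour in a path class $\tau$, the junction vertices are mapped bijectively onto $V\setminus V_\tau$. If a colour in $\tau$ and an index $i$ are chosen uniformly at random, then the vertices of the left junction have independent uniform images in $W_{a_1},\dots,W_{a_{k-1}}$. The same holds on the right.
\end{fact}

Next, choose a maximal collection of intervals of $k-1$ vertices in the long cycles of $F_c$ which avoid the blocks and are separated from each other by at least $k$ vertices. Call them \emph{cuts}. Deleting all holes, junctions and cuts leaves some intervals and some whole cycles, which we call \emph{pieces}. Each piece has at least $k$ vertices and, by maximality, at most $2b$. Every cut is followed by a piece, so the pieces of $F_c$ contain at least $n/3$ vertices.

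Every edge of $F_c$ meets exactly one hole or piece, and we say that it \emph{belongs} to that hole or piece. An edge belonging to a piece is \emph{plain} if it meets no junction.

\subsection{Demands and tiles}

Let $D$ be the set of the following \emph{demands}: the edges of $\Kn$; the \emph{vertex demands} $(c,v)$, where $c$ is a colour in a class $\tau$ and $v\in V_\tau$; and the \emph{hole demands} $(c,i)$, where $c$ is a colour and $i\in\Z_m$.

A word $w\in\Sigma_\tau^{b_\tau}$ is \emph{admissible} if $\tau$ is a cycle class, or if its first $k-1$ letters lie in $\Sigma_\tau^-$ and its last $k-1$ letters lie in $\Sigma_\tau^+$. A \emph{type} is a pair $\kappa=(\tau,w)$ with $w$ admissible, so there are $O(1)$ types. A \emph{tile} of type $\kappa$ is given by a colour $c$ in $\tau$, an index $i\in\Z_m$, and distinct vertices $y_1,\dots,y_{b_\tau}$ whose letters spell $w$. It describes an embedding of the $i$th hole of $F_c$. We regard it as the set of demands consisting of $(c,i)$, all $(c,y_j)$, and the images of the edges that belong to this hole.

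We encode the tiles of type $\kappa$ by a $k$-graph $H_\kappa$ on the symbols
\[\hat\imath,\ \hat g_1,\dots,\hat g_{k-2},\ \hat t,\ \hat y_1,\dots,\hat y_{b_\tau}.\]
It has the edge $\{\hat g_1,\dots,\hat g_{k-2},\hat t,\hat\imath\}$ and the edges $\{\hat g_1,\dots,\hat g_{k-2},\hat t,\hat y_j\}$. It also has one edge for each edge $f$ belonging to the hole. To obtain it, replace the hole vertices of $f$ by their symbols and, if $f$ has $j\ge1$ junction vertices, replace these by $\hat\imath,\hat g_1,\dots,\hat g_{j-1}$. The first $k$ symbols form parts of size one, and the $\hat y_j$ are grouped into parts by their letters in $w$.

The corresponding parts of a second $k$-graph $K_\kappa$ are $k-1$ disjoint copies of $\Z_m$, a copy of $\Z_{m_\tau}$, and the sets $W_a$ for the letters $a$ in $w$. Its edges are all $k$-sets with the index of some edge of $H_\kappa$. Each of them represents a demand.
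\begin{itemize}
\item The edges $\{g_1,\dots,g_{k-2},t,i\}$ and $\{g_1,\dots,g_{k-2},t,v\}$ represent $(c,i)$ and $(c,v)$.
\item An edge contained in $V$ represents itself.
\item An edge $\{i,g_1,\dots,g_{j-1}\}\cup Y$ with $\emptyset\ne Y\subseteq V$ represents $Y$ together with the first $j$ vertices of a junction, as given by \eqref{eq:junction}. We use the left junction if the letters of $Y$ lie in $\Sigma_\tau^-$, and the right one if they lie in $\Sigma_\tau^+$.
\end{itemize}
The last rule makes sense because the first $j$ vertices of either junction determine, and are determined by, $i,g_1,\dots,g_{j-1}$. For the same reason, distinct edges represent distinct demands. We therefore identify $E(K_\kappa)$ with a set $D_\kappa\subseteq D$, and obtain the following.

\begin{fact}\label{fact:tiles}
The tiles of type $\kappa$ are exactly the partite copies of $H_\kappa$ in $K_\kappa$. If the edges of $K_\kappa$ with a given index represent edges of $\Kn$, then they represent precisely the edges with one pattern. Every demand lies in some $D_\kappa$.
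\end{fact}

\subsection{Sparse sets of demands}

Our errors have to be small in the coordinates of every $K_\kappa$, so we measure them along the following lines. Let $e$ be an edge of $\Kn$, and let $S\subsetneq e$ be a single vertex, or a non-empty set of vertices with distinct letters in $[L-1]$. Add a common integer to the second coordinates of the vertices in $S$, keeping $e\setminus S$ fixed. The $k$-sets which arise form a \emph{line}. A line of vertex or hole demands is obtained by varying just one of $g_1,\dots,g_{k-2},t,i$, or by varying $v$ within its part. There are $n^{O(1)}$ lines, each of size $O(n)$.

A vector $J\in\Z^D$ is \emph{$\theta$-bounded} if $\sum_{d\in\lambda}|J(d)|\le\theta n$ for every line $\lambda$. It is \emph{sparse} if it is $o(1)$-bounded. We apply these terms to sets and lists of demands through their multiplicity vectors. A \emph{host} is $\Kn$ or one of the $K_\kappa$. The edges of a host $K$ containing a given $(k-1)$-set are covered by $O(1)$ lines. Hence, if $J$ is $\theta$-bounded,
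\begin{equation}\label{eq:degree}
\sum_{d\in E(K):\,S\subseteq d}|J(d)|=O(\theta n^{k-|S|})\qquad\text{for all }S\subseteq V(K)\text{ with }|S|<k.
\end{equation}

In the next two lemmas, the $\eta_j(d)$ are non-negative numbers with $\sum_j\eta_j(d)=o(1)$ for all $d\in D$.

\begin{lemma}\label{lem:sparse}
Let $Z_1,\dots,Z_M$ be random sets of demands, each meeting every line in $O(1)$ elements. Suppose that $\PP(d_j\in Z_j\text{ for all }j\in I)\le\prod_{j\in I}\eta_j(d_j)$ for all $I\subseteq[M]$ and all demands $d_j$. Then with high probability $\sum_j\one_{Z_j}$ is sparse.
\end{lemma}

\begin{proof}
Choose an integer $r$ with $\sqrt n\le r=o(n)$ such that $\sum_j\sum_{d\in\lambda}\eta_j(d)\le r/6$ for every line $\lambda$. The probability that at least $r$ of the sets meet a given line is at most $(r/6)^r/r!\le2^{-r}$.
\end{proof}

\begin{lemma}\label{lem:greedy}
Let $\gamma>0$ be a constant and let $U_0\subseteq D$ be sparse. Let $\mathcal Z_1,\dots,\mathcal Z_M$ be families of sets of demands, each set meeting every line in $O(1)$ elements. Suppose that for every $j$ and every $\gamma$-bounded $U\subseteq D$, there is a random member of $\mathcal Z_j$ which avoids $U$ and contains each $d$ with probability at most $\eta_j(d)$. Then there are disjoint sets $Z_j\in\mathcal Z_j$ whose union is sparse and avoids $U_0$.
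\end{lemma}

\begin{proof}
Choose the sets in turn, taking $U$ to be the union of $U_0$ and the earlier choices. If $U$ ceases to be $\gamma$-bounded, take all later sets to be empty. By Lemma~\ref{lem:sparse}, the final union is sparse with high probability, and then this never happens.
\end{proof}

\begin{corollary}\label{cor:greedy}
Let $Z_1,\dots,Z_M$ be random sets of $O(1)$ demands, some of whose outcomes are called good. Suppose that
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item each $Z_j$ is good with probability $\Omega(1)$;
\item each $Z_j$ meets any given $\theta$-bounded set with probability $O(\theta)$;
\item $\sum_j\PP(d\in Z_j)=o(1)$ for every $d\in D$.
\end{enumerate}
Then we can choose disjoint good outcomes whose union is sparse and avoids a given sparse set.
\end{corollary}

\begin{proof}
If $\gamma$ is a small constant and $U$ is $\gamma$-bounded, then $Z_j$ is good and avoids $U$ with probability $\Omega(1)$. Condition on this event and apply Lemma~\ref{lem:greedy}.
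\end{proof}

A list of vertex sets of size $O(1)$ in a host $K$ is \emph{thin} if the edges of $K$ inside its members form a sparse list, and every set $S$ with $|S|<k$ lies in $o(n^{k-|S|})$ members. By \eqref{eq:degree}, the first condition implies the second if the members are edges of $K$, or if $K=\Kn$ and the members have at least $k$ vertices.

\begin{lemma}\label{lem:extend}
Enlarge each member of a thin list in a host $K$ by $O(1)$ new random vertices. Suppose that each new vertex is assigned in advance to $O(1)$ members, and takes any given value with probability $O(1/n)$ conditional on all earlier choices. Then with high probability the edges of $K$ inside the enlarged sets form a sparse list.
\end{lemma}

\begin{proof}
By splitting the list into $O(1)$ sublists, we may assume that no two members $S_j$ share a new vertex. Let $Z_j$ be the set of edges which lie inside the enlargement of $S_j$ but not inside $S_j$. For $d\not\subseteq S_j$, the event $d\in Z_j$ prescribes $|d\setminus S_j|$ of the new vertices in one of $O(1)$ ways. So the product bound of Lemma~\ref{lem:sparse} holds with $\eta_j(d)=O(n^{-|d\setminus S_j|})$ for these edges, and $\eta_j(d)=0$ otherwise. Grouping the members by $S=d\cap S_j$ gives
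\[\sum_j\eta_j(d)=\sum_{S\subsetneq d}o(n^{k-|S|})\cdot O(n^{|S|-k})=o(1).\qedhere\]
\end{proof}

\section{Regularising}\label{sec:reg}

We now decide how often to use each type, so that all edges of $\Kn$ are in equal demand. Let $u(\alpha)$ be the probability that $k$ independent uniform letters of $[L]$ have pattern $\alpha$. For a cycle class $\tau$, let $\pi_\tau$ be the uniform distribution on words of length $b_\tau$.

For a path class $\tau$ and a distribution $\pi_\tau$ on its admissible words, consider the random cyclic word of length $L$ given by
\begin{equation}\label{eq:word}
a_{k-1}\dots a_1\ w\ a'_1\dots a'_{k-1}\ x_1\dots x_{L-b-2k+2}.
\end{equation}
Here $w$ has distribution $\pi_\tau$, and the $x_j$ are independent and uniform in $\Sigma_\tau$. A \emph{window} is a sequence of $k$ consecutive letters.

\begin{lemma}\label{lem:words}
For the path classes there are distributions $\pi_\tau$, depending neither on $n$ nor on the offset, with the following properties.
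\begin{enumerate}[label=\textnormal{(\roman*)}]
\item Every admissible word has positive probability.
\item Each letter of $\Sigma_\tau$ occurs $b/|\Sigma_\tau|$ times in $w$ in expectation.
\item If $\tau$ is a uniformly random path class, then the expected number of windows of \eqref{eq:word} with pattern $\alpha$ is $Lu(\alpha)$ for every $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, $O_k$ hides constants that depend only on $k$, and not on $b$. First choose the letters of $w$ independently, each uniformly from the letters allowed at its position. Then (i) and (ii) hold, so each letter of $[L]$ occurs once in \eqref{eq:word} in expectation.

For random $\tau$ and $z\in[L]^k$, let $\nu(z)$ be the expected number of windows equal to $z$. All but at most $6k$ windows consist of independent uniform letters of $\Sigma_\tau$. Each of these equals $z$ with probability
\[\PP(z\in\Sigma_\tau^k)(L-2k+2)^{-k}=(1+O_k(1/L))L^{-k}.\]
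Any other window equals $z$ with probability $O_k(L^{-k})$. So the function $f=L^{1-k}-\nu$ satisfies $\|f\|_\infty=O_k(L^{-k})$, and all its one-dimensional marginals vanish.

Let $E_j$ be the operator that averages over the $j$th coordinate, and write $f=\sum_{S\subseteq[k]}f_S$, where $f_S=\prod_{j\in S}(1-E_j)\prod_{j\notin S}E_j\,f$. The terms with $|S|\le1$ vanish. Permute the coordinates of each remaining term so that two elements of $S$ become $1$ and $k$, and let $\tilde f$ be the sum of the results. Then $\tilde f$ and $f$ have the same total on each pattern, $E_1\tilde f=E_k\tilde f=0$, and $\|\tilde f\|_\infty=O_k(L^{-k})$. Writing $z=z_1z^\circ z_k$, we obtain
\[\tilde f=L^{-2}\sum_{z\in[L]^k}\sum_{x,y\in[L]}\tilde f(z)\bigl(\br{z_1z^\circ z_k}-\br{xz^\circ z_k}-\br{z_1z^\circ y}+\br{xz^\circ y}\bigr).\]

Define $f_\tau$ by keeping only the summands for which $x$, $y$ and all letters of $z$ lie in $\Sigma_\tau$, and dividing each by the probability of this event for a random class. That probability is at least $1/2$, so $\|f_\tau\|_\infty\le8\|\tilde f\|_\infty$. Moreover, $f_\tau$ is supported on $\Sigma_\tau^k$, it satisfies $E_1f_\tau=E_kf_\tau=0$, and its average over $\tau$ is $\tilde f$.

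Choose $b'=\lfloor b/(2k)\rfloor$ disjoint windows within positions $k,\dots,b-k+1$ of $w$. To obtain $\pi_\tau$, resample these windows independently from the distribution $|\Sigma_\tau|^{-k}+f_\tau/b'$ on $\Sigma_\tau^k$. This is everywhere positive because $b$ is large in terms of $k$, so (i) holds. The first $k-1$ letters of a resampled window are still independent and uniform, as are the last $k-1$. Hence (ii) holds, and no other window changes its distribution. So $\nu$ is replaced by $\nu+\tilde f$, which gives (iii).
\end{proof}

For $\kappa=(\tau,w)$, spread a total weight of $mN_\tau\pi_\tau(w)$ evenly over the tiles of type $\kappa$. If $d$ is an edge or a hole demand, let $p_\kappa(d)$ be its load in this family. If $c$ is in class $\tau$ and $v\in W_a$, let $p_\kappa(c,v)$ be $\pi_\tau(w)$ times the number of occurrences of $a$ in $w$. The load of $(c,v)$ is then $p_\kappa(c,v)m/|W_a|$. Set $p_\kappa=0$ outside $D_\kappa$.

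By Fact~\ref{fact:tiles}, for $d\in D_\kappa$ the number $p_\kappa(d)$ is $\Theta(1)$ and depends only on the index of $d$. The load of $d$ is $(1+O(1/n))p_\kappa(d)$. Two distinct edges of $K_\kappa$ span at least $k+1$ vertices, so all pairs have load $O(1/n)$.

Let $\psi_c\colon V(F_c)\to V$ be a uniformly random bijection that agrees with \eqref{eq:junction} on any junctions. For an edge $e$ of $\Kn$, put
\[\rho(e)=\sum_c\sum_f\PP(\psi_c(f)=e),\]
where $f$ runs over the edges of $F_c$ that belong to pieces.

\begin{lemma}\label{lem:balance}
For every edge $e$ we have $\rho(e)=\Theta(1)$ and $\rho(e)+\sum_\kappa p_\kappa(e)=1+o(1)$.
\end{lemma}

\begin{proof}
Let $\alpha$ be the pattern of $e$, and let $\mathcal E$ be the set of edges with this pattern. Then $|\mathcal E|=(1+o(1))u(\alpha)\binom nk$. By Facts~\ref{fact:junction} and~\ref{fact:tiles}, the functions $\rho$ and $p_\kappa$ are constant on $\mathcal E$. Give each hole a word from $\pi_\tau$, and give all other vertices of $F_c$ their letters under $\psi_c$. Then $|\mathcal E|(\rho(e)+\sum_\kappa p_\kappa(e))$ is the expected number of edges with pattern $\alpha$ in all the $F_c$ together.

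Up to an error of $O(1/n)$ for each edge, the letters outside holes and junctions are independent and uniform in $\Sigma_\tau$. So a factor in a cycle class contributes $nu(\alpha)/s+O(1)$.

In a path class, $b+3k-3$ intervals of $k$ vertices meet the hole or a junction of a given block. They correspond to the windows of \eqref{eq:word} that do not consist solely of letters $x_j$, and each is an edge for exactly one offset. On average over the offsets, a factor therefore has $m/s$ edges for each of these windows. It has on average $(L-b-3k+3)m/s+O(1)$ plain edges, which correspond to the other windows. By Lemma~\ref{lem:words}(iii), the average contribution of a factor in a path class is $mLu(\alpha)/s+O(1)=nu(\alpha)/s+O(1)$.

There are $(1-o(1))N$ colours and $Nn/s=\binom nk$, so the second assertion follows. Finally, $e\subseteq V_\tau$ for some class $\tau$, and the $\Omega(n^k)$ plain edges of this class contribute $\Omega(1)$ to $\rho(e)$.
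\end{proof}

Put $p_0=1-\sum_\kappa p_\kappa$. This is $0$ on hole demands, exactly $1-b_\tau/|\Sigma_\tau|$ on the vertex demands of class $\tau$, and $\rho(e)+o(1)$ on an edge $e$. We may therefore define the following \emph{random labelling}: independently, each demand $d$ receives label $\kappa$ with probability $p_\kappa(d)$, and label $0$ with probability $p_0(d)$. Let $G_\kappa$ and $G_0$ be the sets of demands with these labels. We regard $G_\kappa$ as a spanning subgraph of $K_\kappa$.

\section{Embedding the pieces}\label{sec:cover}

A \emph{partial packing} consists of copies in $\Kn$ of the exceptional factors and, for every colour $c$, an injection $\phi_c$ into $V$ of all vertices of $F_c$ outside the holes. We require that $\phi_c$ agrees with \eqref{eq:junction}, and that all edges embedded in this way have distinct images. Its \emph{remainder} $D^*$ consists of all hole demands, all unused edges, and all vertex demands $(c,v)$ with $v$ outside the image of $\phi_c$.

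\begin{lemma}\label{lem:cover}
With high probability, the random labelling is such that some partial packing has a remainder $D^*$ for which $D^*\triangle(D\setminus G_0)$ is sparse.
\end{lemma}

\begin{proof}
We embed the exceptional factors, then the cuts, then almost all pieces, and finally the remaining pieces.

Let $F$ be exceptional, let $\gamma>0$ be a small constant, and let $U$ be $\gamma$-bounded. For a random bijection $V(F)\to V$, call a canonical event \emph{bad} if it maps an edge of $F$ onto an edge in $U$. The factor $F$ has maximum degree at most $k$ and at most $n$ edges. So by \eqref{eq:degree}, any canonical event shares a vertex of $F$ or of $V$ with only $O(\gamma n^k)$ bad events. Apply Lemma~\ref{lem:lll} to the bad events together with any one further canonical event. It shows that we may condition on no bad event occurring, and that each edge of $\Kn$ is then used with probability $O(n^{1-k})$.

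The edges of a line have a common vertex, so a copy of $F$ contains at most $k$ of them. There are $o(n^{k-1})$ exceptional factors, so Lemma~\ref{lem:greedy} gives edge-disjoint copies of them whose union $R$ is sparse. We fix these before exposing any labels.

Now expose the labels of the vertex demands, and let $X_c=\{v:(c,v)\in G_0\}$. With high probability, each $|X_c|$ is within $n^{2/3}$ of the number of vertices in the cuts and pieces of $F_c$. Condition on these sizes. The $X_c$ are then independent uniformly random subsets of the sets $V_\tau$. Independently for each $c$, define $\phi_c$ on the cuts to be a uniformly random injection into $X_c$. Let $Y_c$ be the unused part of $X_c$, so that $|Y_c|\ge n/4$.

A \emph{placement} of a piece $P$ of $F_c$ is an injection $P\to Y_c$. We regard it as the set whose elements are $P$ itself, the vertex demands it uses, and the images of the edges belonging to $P$. For each piece, spread weight $1$ evenly over its placements.

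\begin{claim}\label{cl:loads}
With high probability, the following hold.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item Each piece has load $1$, each $(c,v)$ with $v\in Y_c$ has load $1+o(1)$, and each edge $e$ has load $p_0(e)+o(1)$.
\item Every pair has load $O(n^{-1/3})$.
\item For each piece, vertex demand, or edge outside $R$, the placements which contain it and meet $R$ have total weight $o(1)$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of claim]
The statements in (i) about pieces and vertex demands follow from the definition and the size of $Y_c$. A single colour contributes $O(1/n)$ to the load of an edge $e$. Indeed, each edge contained in a piece contributes $O(n^{-k})$. Any other contributing edge has a cut or junction vertex that is mapped into $e$, so there are $O(1)$ of them, and each contributes $O(1/n)$.

The contributions of different colours are independent. By symmetry, choosing $X_c$, the images of the cuts, and then a uniform placement of $P$ gives these vertices the same distribution as under $\psi_c$. Hence the load of $e$ has mean $\rho(e)$, and (i) follows from Lemma~\ref{lem:bern} with $t=n^{-1/3}$.

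Let $U$ be a $\theta$-bounded set of edges. We show that
\begin{equation}\label{eq:pairs}
\sum_c\sum_{f,f'}\PP\bigl(\psi_c(f)=e,\ \psi_c(f')\in U\bigr)=O(\theta),
\end{equation}
where $f,f'$ run over distinct edges belonging to a common piece of $F_c$. Suppose first that $f'\setminus f$ has a vertex outside the junctions. Given the images of the rest of $f\cup f'$, its image is uniform on $\Omega(n)$ vertices. By \eqref{eq:degree}, the corresponding term is $O(\theta)\PP(\psi_c(f)=e)$.

Otherwise $f'$ meets a junction, and the adjacent buffer vertex lies in both $f'$ and $f$. So $f\cup f'$ lies within this junction and its buffer. Fix the class and the positions of $f,f'$ in a block, and choose the colour and the block uniformly at random. By Fact~\ref{fact:junction}, a vertex of $f'\setminus f$ again has a uniform image on $\Omega(n)$ vertices given the rest. So the same estimate holds for the sum of these terms. As $\rho(e)=O(1)$, this proves \eqref{eq:pairs}.

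Apply \eqref{eq:pairs} with $U=\{e'\}$ and with $U=R$, and use Lemma~\ref{lem:bern} as before. This gives (ii) for pairs of edges and (iii) for edges. Any other pair determines the colour. If it contains an edge, it has load $O(1/n)$ by the first paragraph. Otherwise the same bound is immediate from the uniformity of the placements.

Statement (iii) for pieces follows from \eqref{eq:degree}. For a vertex demand $(c,v)$, consider the placements that map a given $x\in P$ to $v$. They have total weight $1/|Y_c|$. An edge $f$ belonging to $P$ is mapped into $R$ by an $o(1)$ proportion of them, unless $f\cap P=\{x\}$. In that case $f\setminus\{x\}$ is a whole cut or junction. So it suffices to show that only $o(n)$ cuts and junctions $X$ of $F_c$ satisfy $\phi_c(X)\cup\{v\}\in R$. For junctions, these sets lie on two lines by \eqref{eq:junction}, and $R$ is sparse. If we embed the cuts one at a time, each has this property with conditional probability $o(1)$, by \eqref{eq:degree}. Comparison with a binomial variable completes the proof.
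\end{proof}

Now expose the labels of the edges. Keep only the placements whose edges all lie in $G_0\setminus R$, and divide the weight of each by the product of $p_0(e)$ over its edges. Take as ground set the pieces, the demands $(c,v)$ with $v\in Y_c$, and the edges in $G_0\setminus R$. By Claim~\ref{cl:loads}, each element has expected load $1+o(1)$, given that it lies in the ground set. By Corollary~\ref{cor:conc}, applied to the placements through an element with that element removed, with high probability all loads are $1+o(1)$. Pairs still have load $O(n^{-1/3})$.

For $S\subseteq V$ with $|S|<k$, let $\mathcal P_S$ be the set of pieces $P$, of any colour $c$, with an edge $f$ such that $\phi_c(f\setminus P)=S$. Every placement of such a piece contains an edge through $S$, so Claim~\ref{cl:loads}(i) gives $|\mathcal P_S|=O(n^{k-|S|})$. By Corollary~\ref{cor:nibble}, there are disjoint placements such that
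\begin{enumerate}[label=(\alph*)]
\item the uncovered demands of the ground set form a sparse set;
\item each colour has $o(n)$ unplaced pieces;
\item each $\mathcal P_S$ contains $o(n^{k-|S|})$ unplaced pieces.
\end{enumerate}

For each unplaced piece $P$, take a uniformly random injection of $P$ into $V_\tau$ avoiding the images of the adjacent cuts. Let $Z_P$ be the set of vertex demands and edges that it uses, and call $Z_P$ good if it avoids $G_0$. Every demand has a non-zero label with probability $\Omega(1)$, and lies in $Z_P$ with probability $O(1/n)$. So by Corollary~\ref{cor:conc}, with high probability the labelling is such that $Z_P$ is good with probability $\Omega(1)$. Here we take a union bound over all pieces and all possible images of their adjacent cuts.

Condition (ii) of Corollary~\ref{cor:greedy} holds because every demand in $Z_P$ involves a random vertex. Condition (iii) holds for vertex demands by (b). For an edge $e$, by (c) the relevant sum is $\sum_{S\subsetneq e}o(n^{k-|S|})O(n^{|S|-k})=o(1)$. We can therefore embed the remaining pieces using disjoint sets of demands outside $G_0\cup R$, with sparse union $R'$. This completes a partial packing. The set $D^*\triangle(D\setminus G_0)$ is contained in the union of $R$, $R'$ and the set in (a), so it is sparse.
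\end{proof}

\section{Absorbing lemma}\label{sec:absorb}

We now show that the holes can take up exactly what a partial packing leaves over.

\begin{lemma}\label{lem:absorb}
With high probability, the random labelling has the following property. If $D^*$ is the remainder of a partial packing and $D^*\triangle(D\setminus G_0)$ is sparse, then $D^*$ can be partitioned into tiles.
\end{lemma}

Let $\Lambda_\kappa\subseteq\Z^D$ be the group generated by the vectors $\one_Q$ for the tiles $Q$ of type $\kappa$. To apply Theorem~\ref{thm:design}, we need to split $D^*$ into typical subgraphs of the $K_\kappa$ whose indicator vectors lie in the groups $\Lambda_\kappa$. We first find such a splitting in which demands may have any integer multiplicity, and then make all multiplicities $0$ or $1$.

\subsection{Signed tilings}

A \emph{shift} is a vector $\br{Ax}-\br{Ay}$ with $|A|=k-1$. A \emph{rectangle} is a vector
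\[\br{Axx'}-\br{Ayx'}-\br{Axy'}+\br{Ayy'}\]
with $|A|=k-2$. In both cases $A\subseteq V$, and the other vertices are distinct and lie in $V\setminus A$. The \emph{span} of such a vector is the set of $k+1$ or $k+2$ vertices involved.

\begin{lemma}\label{lem:moves}
Let $J\in\Z^D$ be sparse and supported on the edges of $\Kn$, with $\sum_eJ(e)=0$. Then $J$ is a sum of shifts whose spans form a thin list in $\Kn$. If $\sum_{e\ni v}J(e)=0$ for all $v\in V$, then the same holds with rectangles in place of shifts.
\end{lemma}

\begin{proof}
Write $J=\sum_{r\in[M]}(\br{e_r}-\br{e'_r})$ without cancellation, so the edges $e_r,e'_r$ form a thin list. Below, each new vertex is chosen uniformly from the vertices of $V$ outside the sets to which it is added. By Lemma~\ref{lem:extend}, we may assume that each enlarged list is thin.

For the first assertion, add the same set $C_r$ of $k$ new vertices to $e_r$ and to $e'_r$. Changing $e_r$ into $C_r$ and then into $e'_r$, one vertex at a time, gives the shifts.

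For the second, pair the occurrences of each vertex among the $e_r$ with its occurrences among the $e'_r$. This gives a $k$-regular bipartite multigraph, which splits into $k$ perfect matchings by K\"onig's theorem. So there are permutations $\sigma_1,\dots,\sigma_k$ of $[M]$ such that we can write
\[e_r=\{x_{r,1},\dots,x_{r,k}\},\qquad e'_r=\{x_{\sigma_1(r),1},\dots,x_{\sigma_k(r),k}\}.\]
Write each $\sigma_j$ as a composition $\iota_j\circ\iota'_j$ of two involutions. Take new vertices $y_{r,j}$, and add $y_{r,j}$, $y_{\iota_j(r),j}$ and $y_{\sigma_j(r),j}$, for all $j\in[k]$, to both $e_r$ and $e'_r$. Call the enlarged sets $S_r$ and $S'_r$.

We reduce our expression for $J$ to zero as follows. First replace each $x_{r,j}$ in turn by $y_{r,j}$, in its positive and its negative term simultaneously. Then, for each $j$, exchange the $j$th entries of the positive terms along the transpositions of $\iota_j$, and afterwards along those of $\iota'_j$. At the end, the $r$th positive term equals the $r$th negative term. Each step subtracts a vector
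\begin{equation}\label{eq:swap}
(\br{Ax}-\br{Ay})-(\br{Bx}-\br{By}),
\end{equation}
where each of $Axy$ and $Bxy$ has $k+1$ vertices and lies in some $S_r$ or $S'_r$. Every $S_r$ and $S'_r$ is used $O(1)$ times, so the sets $Axy$ and $Bxy$ form a thin list.

Finally, for each vector \eqref{eq:swap}, add the same set $C$ of $k-1$ new vertices to $Axy$ and to $Bxy$. Changing $A$ into $C$ and then into $B$, one vertex at a time, writes \eqref{eq:swap} as a sum of $2k-2$ rectangles whose spans lie in these enlarged sets.
\end{proof}

The next lemma is where we use that cycles have at least $k+2$ vertices.

\begin{lemma}\label{lem:realise}
Consider a sum of rectangles, or, if $s\nmid k$, a sum of shifts, whose spans form a thin list in $\Kn$. Then it can be written as $\sum_j\pm\one_{Q_j}$ for tiles $Q_j$ such that $\sum_j\one_{Q_j}$ is sparse.
\end{lemma}

\begin{proof}
For each rectangle or shift, choose a class $\tau$ such that $V_\tau$ contains its span. Choose $k+2$ consecutive positions in the holes of this class, renumbered as $0,\dots,k+1$, such that $1,\dots,k$ form an edge. In a path class, avoid the first and last $k-1$ positions of the hole. We describe two or four tiles which have the same colour and index $i$, and agree in all unspecified positions.

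Consider a rectangle, and suppose first that the holes are not cycles on $2k$ vertices. Fill positions $0,\dots,k+1$ with $y,x,A,x',y'$. Obtain three more tiles by exchanging $x$ with $y$, or $x'$ with $y'$, or both. Take the sum of the four tiles, changing the sign with each exchange. The hole and vertex demands cancel. So do the images of an edge, unless it contains exactly one of the positions $0,1$ and exactly one of $k,k+1$. The only intervals with this property are $\{1,\dots,k\}$ and its complement in the cycle, and the complement does not have $k$ vertices. Hence the sum is the given rectangle.

If the holes are cycles on $2k$ vertices, put $x$ or $y$ in position $1$, put $A$ in positions $2,\dots,k-1$, and put $x'$ or $y'$ in position $k$. Only one edge contains both positions $1$ and $k$, so the alternating sum of these four tiles is again the rectangle.

For a shift, fill positions $1,\dots,k+1$ with $A,x,y$ in one tile and with $A,y,x$ in the other. An edge containing exactly one of the positions $k,k+1$ ends at $k$ or starts at $k+1$. The latter is impossible as $s\nmid k$, so the difference of the two tiles is the shift.

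In each case, fix admissible letters for the unspecified positions. Choose the colour, the index and the vertices in these positions uniformly at random, keeping the vertices distinct and outside the span. For each type $\kappa$, the sets of specified vertices of the tiles of type $\kappa$ form a thin list in $K_\kappa$. So Lemma~\ref{lem:extend} shows that with high probability the sum of all these tiles is sparse.
\end{proof}

\begin{lemma}\label{lem:signed}
Suppose that each $G_\kappa$ contains disjoint tiles of type $\kappa$ which cover all but a sparse subset of it. Let $D^*$ be as in Lemma~\ref{lem:absorb}. Then there are $z_\kappa\in\Lambda_\kappa$ such that $\sum_\kappa z_\kappa=\one_{D^*}$ and each $z_\kappa-\one_{G_\kappa}$ is sparse.
\end{lemma}

\begin{proof}
Subtract all the given tiles from $\one_{D^*}$, and call the result $J$. Then $J$ is sparse. It suffices to reduce $J$ to zero by adding and subtracting tiles whose unsigned sum is sparse. We deal in turn with hole demands, vertex demands and edges.

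On hole demands, $J$ takes the values $0$ and $1$. For each $(c,i)$ with value $1$, fix a type in the class of $c$ and subtract a uniformly random tile of that type containing $(c,i)$. By Lemma~\ref{lem:extend}, we may assume that the sum of these tiles is sparse. Now $J$ vanishes on hole demands.

For each colour $c$ we have subtracted exactly $m$ tiles, and $D^*$ contains exactly $mb_\tau$ vertex demands of colour $c$. So $\sum_vJ(c,v)=0$. Hence the restriction of $J$ to vertex demands is a sum, without cancellation, of vectors $\br{(c,x)}-\br{(c,y)}$. For each of them, take two tiles of colour $c$ which have $x$ and $y$, respectively, in position $k$ and otherwise agree. Fix admissible letters for the other positions, choose the index and the other vertices at random, and subtract the difference of the two tiles. By Lemma~\ref{lem:extend}, we may again assume that the sum of the tiles used is sparse. Now $J$ is sparse and supported on edges.

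Counted with signs, the tiles subtracted so far contain each hole demand once. All tiles for a given hole have the same number of edges, so
\[\sum_eJ(e)=\binom nk-\sum_je(F_j)=0.\]
If $s\nmid k$, we finish by applying Lemmas~\ref{lem:moves} and~\ref{lem:realise} with shifts.

Suppose that $s\mid k$, so that every factor is regular of degree $k/s$. Fix a colour $c$ and a vertex $v$. Count, with signs, the edges at $v$ in the partial embedding of $F_c$ and in the subtracted tiles of colour $c$. If $v\in V_\tau$, then $\phi_c$ and these tiles together use $(c,v)$ once, and each use contributes $k/s$. If $v\notin V_\tau$, then $v$ is the image of a junction vertex. Every tile for the adjacent hole supplies the same number of edges at $v$, namely the number missing from the partial embedding. So the count is $k/s$ in both cases. Including the exceptional factors, we get
\[\sum_{e\ni v}J(e)=\binom{n-1}{k-1}-\frac{Nk}s=0.\]
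We finish by applying Lemmas~\ref{lem:moves} and~\ref{lem:realise} with rectangles.
\end{proof}

\subsection{Absorbing structures}

Let $\kappa\ne\kappa'$ and $d\in D_\kappa\cap D_{\kappa'}$. We construct a structure which has the effect, modulo $\Lambda_\kappa$ and $\Lambda_{\kappa'}$, of moving $d$ from one type to the other.

View $d$ as a point $x$ in a product $\Gamma$ of $k$ cyclic groups. For a vertex or hole demand, the coordinates are $g_1,\dots,g_{k-2},t$ and one of $v,i$. For an edge, they are its vertices in a fixed order, each ranging over its own part $W_a$. Every point of $\Gamma$ represents a demand in $D_\kappa\cap D_{\kappa'}$, unless two of its coordinates are the same vertex of $V$.

As an edge of $K_\kappa$, the demand $d$ has $k$ vertices, each in a cyclic group. By \eqref{eq:junction}, adding $1$ to the $j$th of them corresponds to adding a fixed element $u_j\in\Gamma$. This is a unit vector, except that the vertex $i$ of an edge meeting a junction moves all its junction vertices together. Define $u_{k+1},\dots,u_{2k}$ in the same way from $K_{\kappa'}$. The subgroup $\Z u_j$ has order $\Theta(n)$, and the demands represented by any one of its cosets are distinct and lie on a line.

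Choose $r_j\in\Z u_j$ independently and uniformly, and put $x_S=x+\sum_{j\in S}r_j$ for $S\subseteq[2k]$. We call this a \emph{random cube} for $(d,\kappa,\kappa')$. It is \emph{proper} if the points $x_S$ represent distinct demands $d_S$. In that case let $Z=\{d_S:S\ne\emptyset\}$, and otherwise let $Z=\emptyset$.

\begin{lemma}\label{lem:cube}
Random cubes have the following properties.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item A cube is proper with probability $1-O(1/n)$.
\item The set $Z$ meets any given $\theta$-bounded set with probability $O(\theta)$.
\item Consider a list of triples $(d,\kappa,\kappa')$ whose first entries form a sparse list. For every demand $d'$, the sum of $\PP(d'\in Z)$ over these triples is $o(1)$.
\item For a proper cube, $\sum_S(-1)^{|S|}\br{d_S}\in\Lambda_\kappa\cap\Lambda_{\kappa'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
No $u_j$ moves two vertices in the same part $W_a$. So the difference of two such coordinates of $x_S$ either keeps its non-zero value in $x$ or is uniformly distributed. Hence $x_S$ represents a demand with probability $1-O(1/n)$. If $j\in S\setminus S'$ and we fix all variables except $r_j$, then at most $k!$ values of $r_j$ make $x_S$ and $x_{S'}$ represent the same demand. This proves (i).

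For $S\ne\emptyset$, fix all variables except one $r_j$ with $j\in S$. Then $x_S$ is uniform on a coset of $\Z u_j$, which gives (ii).

For (iii), there are $O(1)$ possibilities for $\Gamma$, the vectors $u_j$, a set $S\ne\emptyset$, and a point $x'\in\Gamma$ representing $d'$. Fix these. The sum of $\PP(x_S=x')$ over the relevant triples is the expected number of them whose starting point is $x'-\sum_{j\in S}r_j$. Given all but one of these $r_j$, this point is uniform on a coset of $\Z u_j$. As the list is sparse, the expectation is $o(1)$.

For (iv), fix $S'\subseteq\{k+1,\dots,2k\}$, and write $d_{S'}=\{v_1,\dots,v_k\}$ as an edge of $K_\kappa$. There are vertices $v'_j$, in the same part as $v_j$, such that for $S\subseteq[k]$ the edge $d_{S\cup S'}$ is obtained by replacing $v_j$ with $v'_j$ for all $j\in S$. Take an edge $f$ of $H_\kappa$ with the same index. Consider $2^k$ partite copies of $H_\kappa$ which agree outside $f$ and map the $j$th vertex of $f$ to $v_j$ or $v'_j$ in all possible ways. Every other edge of $H_\kappa$ misses a vertex of $f$, so it cancels in their alternating sum. Thus $\sum_{S\subseteq[k]}(-1)^{|S|}\br{d_{S\cup S'}}\in\Lambda_\kappa$. Summing over $S'$ with signs gives membership of $\Lambda_\kappa$, and the argument for $\Lambda_{\kappa'}$ is symmetric.
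\end{proof}

Call a proper cube \emph{good} if $d_S$ has label $\kappa$ whenever $|S|$ is odd, and label $\kappa'$ whenever $|S|$ is even and positive. To \emph{switch} it is to interchange these two labels on $Z$. By Lemma~\ref{lem:cube}(iv), switching changes $\one_{G_\kappa}$ by $-\br d$ modulo $\Lambda_\kappa$, and changes $\one_{G_{\kappa'}}$ by $+\br d$ modulo $\Lambda_{\kappa'}$. The label of $d$ itself plays no role.

\subsection{Proof of Lemma~\ref{lem:absorb}}

\begin{proof}[Proof of Lemma~\ref{lem:absorb}]
Choose a constant $\beta>0$ such that $p_\kappa\ge2\beta$ on $D_\kappa$ and all parts of $K_\kappa$ have sizes between $\beta n$ and $n/\beta$, for every $\kappa$. Let $h$ be large enough for Theorem~\ref{thm:design} to apply to $\beta$ and every $H_\kappa$. With high probability, the labelling has the following properties, none of which refers to $D^*$.
\begin{enumerate}[label=(G\arabic*)]
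\item Each $G_\kappa$ is $(o(1),h)$-typical, and each index has density within $o(1)$ of the value of $p_\kappa$ on it.
\item Each $G_\kappa$ contains disjoint tiles of type $\kappa$ which cover all but a sparse subset of it.
\item For every triple $(d,\kappa,\kappa')$, a random cube is good with probability $\Omega(1)$.
\end{enumerate}
Indeed, (G1) follows from Lemma~\ref{lem:bern}, since $G_\kappa$ contains the edges of $K_\kappa$ independently, with probabilities that depend only on the index.

For (G2), take the tiles of type $\kappa$ inside $G_\kappa$ with their weights from Section~\ref{sec:reg}, and divide the weight of each tile $Q$ by $\prod_{d\in Q}p_\kappa(d)$. Given that $d\in G_\kappa$, its load has mean $1+O(1/n)$, and by Corollary~\ref{cor:conc} it is $1+o(1)$ with high probability. Pairs have load $O(1/n)$. So (G2) follows from Corollary~\ref{cor:nibble}, applied to the intersections of $G_\kappa$ with the lines.

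For (G3), weight the sets $Z$ of the proper cubes by their probabilities. By Lemma~\ref{lem:cube}(i) and (ii), the total weight is $1-o(1)$ and every demand has load $O(1/n)$. Each proper cube is good with probability $\Omega(1)$ over the labelling, so Corollary~\ref{cor:conc} applies.

Fix such a labelling and let $D^*$ be given. Partition $D^*$ into sets $G'_\kappa\subseteq D_\kappa$ by keeping all non-zero labels, and assigning each $d\in D^*\cap G_0$ to some $\kappa$ with $d\in D_\kappa$. Then each $G'_\kappa\triangle G_\kappa$ is sparse. Take $z_\kappa$ from Lemma~\ref{lem:signed}. The vectors $z_\kappa-\one_{G'_\kappa}$ are sparse, are supported on the sets $D_\kappa$, and sum to zero. Pair their negative and positive units at each demand. This gives a list of triples $(d,\kappa,\kappa')$, with sparse first entries, such that moving $\br d$ from $\kappa$ to $\kappa'$ for every triple turns $(\one_{G'_\kappa})_\kappa$ into $(z_\kappa)_\kappa$.

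By (G3), Lemma~\ref{lem:cube} and Corollary~\ref{cor:greedy}, we can choose a good cube for each triple so that the sets $Z$ are disjoint, have sparse union, and avoid the sparse set $D\setminus(G_0\cup D^*)$. Switch all these cubes. We obtain a partition of $D^*$ into sets $G''_\kappa\subseteq D_\kappa$ with $\one_{G''_\kappa}-z_\kappa\in\Lambda_\kappa$, and hence $\one_{G''_\kappa}\in\Lambda_\kappa$. Each $G''_\kappa\triangle G_\kappa$ is sparse, so by \eqref{eq:degree}, property (G1) also holds for $G''_\kappa$. Theorem~\ref{thm:design} now decomposes each $G''_\kappa$ into partite copies of $H_\kappa$, and these are tiles by Fact~\ref{fact:tiles}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the theorem fails for some $k$. Then for some $\ell$ there is a sequence of counterexamples with $n\to\infty$. Pass to a subsequence and cut the factors as in Section~\ref{sec:tiles}. For large $n$, some labelling satisfies both Lemma~\ref{lem:cover} and Lemma~\ref{lem:absorb}. So there is a partial packing whose remainder $D^*$ is partitioned into tiles.

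Every hole demand lies in exactly one of these tiles, so they extend each $\phi_c$ to all of $V(F_c)$. The tiles use each vertex demand of $D^*$ exactly once and use no others, so each extension is a bijection onto $V$. They also use exactly once each edge that the partial packing left unused, and no other edge. Hence the copies $\phi_c(F_c)$, together with the copies of the exceptional factors, decompose $\Kn$. This is a contradiction.
\end{proof}

\section{Open problems}\label{sec:open}

Proposition~\ref{prop:short} shows that tight cycles on $k+1$ vertices bring further divisibility conditions. It would be interesting to know how many longer cycles are needed to overcome them.

\begin{question}
Let $n$ be large with $n\mid\binom nk$. For which tight cycle factors $F$, with cycles on $k+1$ vertices allowed, does $\Kn$ decompose into copies of $F$?
\end{question}

The change of coordinates in Section~\ref{sec:tiles} works because the edges of a hole meet each junction in a nested family of sets. This fails already for powers of tight cycles.

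\begin{question}
Which $n$-vertex $k$-graphs of bounded bandwidth decompose $\Kn$?
\end{question}

Finally, our use of Theorem~\ref{thm:design} forces $n$ to be very large in terms of $k$. In particular, Corollary~\ref{cor:wreath} says nothing about the wreath conjecture when $n$ and $k$ are comparable, for instance when $n=2k+1$.

\end{document}
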